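\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}

\title[Haupt's theorem for rank two loci]{Haupt's theorem for rank two loci and the classification of Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Eskin, Filip and Wright, all but finitely many non-arithmetic Teichm\"uller curves of a given genus lie in finitely many four-dimensional orbit closures of rank two defined over $\Q$. We prove a version of Haupt's theorem for every such orbit closure, together with a uniqueness statement. With finitely many exceptions, each class of eigenform periods is realized by exactly one Teichm\"uller curve, and these curves are classified by their discriminant and a congruence invariant of fixed level. In particular, the number of non-arithmetic Teichm\"uller curves of a given genus and discriminant is bounded in terms of the genus alone.
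\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be a nonzero holomorphic $1$-form on a closed Riemann surface $X$ of genus $g\geq 2$. If the $\GL_2^+(\R)$-orbit of $(X,\omega)$ is closed in its stratum, we call it a \emph{Teichm\"uller curve}. The \emph{order} of the curve is the ring of real numbers that multiply the group of absolute periods of $\omega$ into itself. It is an order in the trace field, and the curve is \emph{non-arithmetic} if its order is not $\Z$.

Haupt \cite{Haupt} determined which characters of $H_1(X;\Z)$ are the periods of a holomorphic $1$-form, and Kapovich \cite{Kap} gave a proof based on Ratner's theorem. Bainbridge, Johnson, Judge and Park \cite{BJJP} and Le Fils \cite{LF} solved the same problem within each stratum. The companion question asks how far the periods determine the form. It is studied in \cite{CDF,Win1,Win2} in settings where forms can be deformed without changing their periods. Here we consider both questions on the loci that contain the infinite families of non-arithmetic Teichm\"uller curves. These loci have no isoperiodic deformations, and for the periods of an eigenform the second question is the classification problem for Teichm\"uller curves.

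By a \emph{rank two locus} we will always mean an affine invariant submanifold $\M$ of complex dimension $4$ that is defined over $\Q$ and whose tangent space injects into absolute cohomology. Eskin, Filip and Wright \cite[Theorem 1.5]{EFW} proved that in each genus finitely many rank two loci contain all but finitely many non-arithmetic Teichm\"uller curves. Examples are the stratum $\Omega\M_2(2)$ \cite{Calta,Mc03}, the Prym loci in genus $3$ and $4$ \cite{Mc06}, the gothic locus \cite{MMW}, a further locus in genus $4$ \cite{EMMW}, and loci of covers of these. The curves in $\Omega\M_2(2)$ were classified by McMullen \cite{Mc05}, after a special case due to Hubert and Leli\`evre \cite{HL}. Those in the Prym loci were classified by Lanneau and Nguyen \cite{LN1,LN2}. These proofs rest on explicit lists of cylinder diagrams. In the gothic locus the Euler characteristics are known \cite{MT}, but to our knowledge the number of curves of a given discriminant was not known to be bounded. We treat all rank two loci at once.

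Fix a rank two locus $\M$ and a point $(X,\omega)\in\M$. Let $H$ be the quotient of $H_1(X,Z(\omega);\Q)$ by the annihilator of the tangent space to $\M$. It is a $4$-dimensional rational vector space with a symplectic form $\langle\cdot,\cdot\rangle$ dual to the cup product. The image $H_\Z$ of $H_1(X;\Z)$ is a lattice in $H$. Let $\Gamma\subset\Sp(H_\Z)$ be the monodromy group of $\M$, and let $\widehat\M\to\M$ be the associated cover with deck group $\Gamma$. Integration assigns to each point of $\widehat\M$ a character $\chi\colon H\to\C$ of positive area. We say that these characters are \emph{realized in $\M$}.

Let $\Lambda$ be the lattice of self-adjoint endomorphisms of $H_\Z$ of trace zero. Each $T\in\Lambda$ satisfies $T^2=D(T)\cdot I$, and the \emph{discriminant} $D$ is a quadratic form of signature $(3,2)$ on $\Lambda$. Let $\Lambda^+$ be the set of primitive vectors of positive discriminant. An \emph{eigencharacter} of $T\in\Lambda^+$ is a character of positive area such that $\chi\circ T=\sqrt{D(T)}\,\chi$. The eigencharacters of $T$ form one $\GL_2^+(\R)$-orbit, and each of them determines $T$.

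\begin{thm}\label{thm:main}
For every rank two locus $\M$ there are positive integers $D_0$ and $N$ with the following properties.
\begin{enumerate}
\item Every character of positive area is realized in $\M$, except possibly the eigencharacters of vectors $T\in\Lambda^+$ with $D(T)\leq D_0$.
\item If $T\in\Lambda^+$ and $D(T)>D_0$, then the forms in $\M$ that realize eigencharacters of $T$ make up exactly one Teichm\"uller curve $V_T$. All but finitely many Teichm\"uller curves in $\M$ arise in this way.
\item For two such vectors, $V_T=V_{T'}$ if and only if $D(T)=D(T')$ and the images of $T$ and $T'$ in $\Lambda/N\Lambda$ lie in the same $\Gamma$-orbit.
\end{enumerate}
\end{thm}

The orbit in $\Lambda/N\Lambda$ plays the role of McMullen's spin invariant. Square discriminants, which correspond to torus covers, are included.

\begin{cor}\label{cor:count}
In a rank two locus, the number of Teichm\"uller curves of discriminant $D$ is an eventually periodic function of $D$. For each $g$ there is a constant $C(g)$ such that at most $C(g)$ non-arithmetic Teichm\"uller curves of genus $g$ have any given order.
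\end{cor}

We do not compute $N$, $\Gamma$ or the exceptional curves for any particular locus. The constant $D_0$ is ineffective, because it comes from \cite{EMM}.

Part (1) of Theorem \ref{thm:main} will follow by Kapovich's method from the next result.

\begin{thm}\label{thm:arith}
The monodromy group $\Gamma$ of a rank two locus has finite index in $\Sp(H_\Z)$.
\end{thm}

The main work lies in the uniqueness statement. Call $T\in\Lambda^+$ a \emph{vector of} a Teichm\"uller curve $V$ if some point of $\widehat\M$ over $V$ realizes an eigencharacter of $T$.

\begin{prop}\label{prop:unique}
There are $D_0$ and $N$ such that the following holds. If $T$ and $T'$ are vectors of Teichm\"uller curves $V,V'\subset\M$, with $D(T)=D(T')>D_0$ and $T\equiv T'\pmod{N\Lambda}$, then $V=V'$.
\end{prop}

In \S\ref{sec:chart} we show that every rank two locus has a chart with the same linear algebra as the L-shaped surfaces of genus two. On this chart a finite-index part of McMullen's butterfly moves \cite{Mc05} is available. From this we deduce Theorem \ref{thm:arith}, and then Theorem \ref{thm:main} and Corollary \ref{cor:count} assuming Proposition \ref{prop:unique}. In \S\ref{sec:moves} we prove the proposition. The difficulty is that the available moves need not be described by congruences. The last step, which passes through a well-chosen prime, is in the spirit of the solution of the congruence subgroup problem \cite{BMS}.

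\section{The period map and pairs of cylinders}\label{sec:chart}

We identify $\C$ with $\R^2$ and write $A_\chi(x,y)=\det(\chi(x),\chi(y))$. A \emph{cylinder class} on a surface in $\M$ is the set of all maximal cylinders whose core curves span a given line in $H$. We use the following results.

\begin{itemize}
\item[(F1)] A closed $\GL_2^+(\R)$-invariant subset of a stratum is a finite union of affine invariant submanifolds, and there are countably many of these \cite{EMM}. The tangent space of each projects to a symplectic subspace of absolute cohomology \cite{AEM}, half of whose dimension is the \emph{rank}.
\item[(F2)] Shearing or stretching all the cylinders of a class by the same matrix keeps a surface in $\M$. Some horizontally periodic surface in $\M$ has horizontal core curves that span a plane in $H$ \cite{Wright}.
\item[(F3)] Suppose that the cylinders of a class do not cover the surface and are collapsed in the direction of a saddle connection that crosses one of them. Then the orbit closure of each component of the limit has dimension less than $\dim\M$ \cite{MW}; see also \cite{CW}.
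\end{itemize}

By (F1), a proper closed invariant subset of $\M$ is a finite union of Teichm\"uller curves. This applies to the self-intersection locus of $\M$, so we may replace $\M$ by its normalization. The period map $\widehat\M\to\operatorname{Hom}(H,\R^2)$ is open, and it is equivariant for $\Gamma$ and $\GL_2^+(\R)$.

The first lemma is standard; compare \cite{Mc03}.

\begin{lem}\label{lem:closed}
A surface in $\M$ has closed orbit if and only if it realizes an eigencharacter. There are finitely many Teichm\"uller curves of each discriminant in $\M$.
\end{lem}

\begin{proof}
Since $\Lambda$ is discrete, the surfaces realizing eigencharacters of discriminant $D$ form a proper closed invariant set. It is therefore a finite union of closed orbits.

Conversely, a surface with closed orbit has a lattice Veech group \cite{SW}, and so it has an affine pseudo-Anosov map. A power of this map induces an element $f\in\Gamma$. It preserves the plane spanned by $\operatorname{Re}\chi$ and $\operatorname{Im}\chi$, and its eigenvalues on that plane are simple eigenvalues of $f$ \cite{Mc03}. Hence $f+f^{-1}$ is self-adjoint and not scalar, and $\chi$ is an eigenvector of it. A rational multiple of its traceless part is the required $T$.
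\end{proof}

\begin{lem}\label{lem:dense}
Let $U\subset\widehat\M$ be open and nonempty, and let $N\geq1$. All but finitely many Teichm\"uller curves $V\subset\M$ have the following property. For each vector $T$ of $V$, some point of $U$ lies over $V$ and has vector congruent to $T$ modulo $N\Lambda$.
\end{lem}

\begin{proof}
Let $\M_N$ be the quotient of $\widehat\M$ by the subgroup of $\Gamma$ that acts trivially on $\Lambda/N\Lambda$. It is a connected finite cover of $\M$. Let $F\subset\M_N$ be the closed set of points whose orbit misses the image of $U$. The topological boundary $\partial F$ is closed, invariant and nowhere dense, and so is its image in $\M$. Thus $\partial F$ is a finite union of closed orbits, and its complement is connected. Since $F\neq\M_N$, we conclude that $F=\partial F$. Every curve outside the image of $F$ has the stated property.
\end{proof}

\subsection{A chart with two cylinder classes}

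We first recall some consequences of (F2); compare \cite{MW}. Let $\Cc$ be a cylinder class with heights $h_j$ and consistently oriented core curves $c_j$, spanning the line $\Q\gamma\subset H$. The derivative of the shear is the relative cohomology class $\sigma=\sum h_jc_j^*$, where $c_j^*$ is intersection with $c_j$. It is tangent to $\M$. Its cup product with a tangent vector $\eta$ is $\pm\sum h_j\eta(c_j)$, so $\sigma$ is a nonzero multiple of $\langle\gamma,\cdot\rangle$. Moreover, the classes $c_j^*$ of disjoint cylinders are linearly independent. These observations give the following.

\begin{itemize}
\item[(C1)] A saddle connection that does not enter the open cylinders of $\Cc$ has its class in $\gamma^\perp$.
\item[(C2)] Under a small deformation in $\M$, no new cylinder joins $\Cc$, and the ratios of the $h_j$ are constant.
\item[(C3)] There are at most two cylinder classes in any direction, since their classes $\sigma$ are independent and span an isotropic subspace.
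\end{itemize}

By (F2) and (C3), some surface $X_0\in\M$ is the union of two horizontal cylinder classes $\Cc_1$ and $\Cc_2$. Their lines $\Q\gamma_1$ and $\Q\gamma_2$ span a Lagrangian plane $L$. Fix a lift of $X_0$ to $\widehat\M$, and perturb it to a surface $X$ with $A_\chi(\gamma_1,\gamma_2)>0$.

On $X$ the two classes are not parallel. Their open cylinders are still disjoint, because transverse closed geodesics cross with constant sign and the algebraic intersection numbers vanish. Let $\Delta$ be the part of $X$ outside both classes. It has positive area, since $X$ is connected and the two classes have no boundary saddle connection in common.

\begin{lem}\label{lem:chart}
After rescaling $\gamma_1$, there is a basis $\gamma_1,\delta_1,\gamma_2,\delta_2$ of $H$ with the following property. On the set
\[
\Dc=\{\chi: A_\chi(\gamma_1,\delta_1)>0,\ A_\chi(\gamma_2,\delta_2)>0,\ A_\chi(\gamma_1,\gamma_2)>0\}
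\]
the period map has a section $\chi\mapsto X(\chi)$ through $X$, and the three determinants are the areas of $\Cc_1$, $\Cc_2$ and $\Delta$ on $X(\chi)$.
\end{lem}

\begin{proof}
Extend the boundary saddle connections of $\Cc_1$ and $\Cc_2$ to a triangulation of $X$ by saddle connections. By (C1), each edge that crosses neither class has its class in $L^\perp=L$. Since $\chi$ is injective on $L\otimes\R$, the boundary edges of $\Cc_i$ have classes in $\Q\gamma_i$. In particular, they remain boundary edges on nearby surfaces.

Let $\delta_i$ be the class of an edge crossing a cylinder of $\Cc_i$. If $s$ is another such edge, then $A_\chi(\gamma_i,s)/A_\chi(\gamma_i,\delta_i)$ is locally constant by (C2). Hence $s\in\Q\gamma_i+\Q\delta_i$. So the area of each triangle is a rational multiple of one of the three determinants. Rescale $\gamma_1$, and then $\delta_1$ and $\delta_2$, so that the three total areas are as stated. The four vectors form a basis because the area form is nondegenerate.

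The triangulation now defines a surface $X(\chi)$ for every $\chi\in\Dc$. It is obtained from $X$ by applying an element of $\GL_2^+(\R)$ and then shearing and stretching $\Cc_1$ and $\Cc_2$, so it lies in $\M$. The quotient of $\Dc$ by $\GL_2^+(\R)$ is a product of two half-planes, so the family lifts to $\widehat\M$.
\end{proof}

Consider the following planes, with the ordered bases shown:
\[
E_1=\operatorname{span}(\gamma_2,\ \delta_2-\gamma_1),\qquad
E_2=\operatorname{span}(-\gamma_1,\ \delta_1+\gamma_2).
\]
The formula for the total area shows that $E_i$ is the symplectic complement of $\operatorname{span}(\gamma_i,\delta_i)$.

Collapse $\Cc_1$ by scaling $\chi(\delta_1)$ to zero. The limit $Y(\chi)$ is a closed translation surface, possibly disconnected. It is made from the triangles outside $\Cc_1$ by gluing the edges that bordered $\Cc_1$, after subdividing them at rational points. The pattern of gluing does not depend on $\chi$. Every edge of $Y(\chi)$ has a class in $\gamma_1^\perp=E_1\oplus\Q\gamma_1$, on which $\chi$ gives its period.

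\begin{lem}\label{lem:torus}
Every closed curve on $Y(\chi)$ has its class in $E_1$.
\end{lem}

\begin{proof}
Let $Y_j(\chi)$ be a component. By (F3) its orbit closure has dimension at most $3$, and hence rank one. There are countably many orbit closures, so for an open set of $\chi$ the surfaces $Y_j(\chi)$ lie in a single one. It follows that the image of $H_1(Y_j;\Q)\to\gamma_1^\perp$ is a plane $F_j$. In particular, $Y_j(\chi)$ is a torus cover, and its area is a constant multiple of the determinant of $\chi$ on $F_j$.

By counting triangles, this area also equals
\[
r_jA_\chi(\gamma_2,\delta_2)+s_jA_\chi(\gamma_1,\gamma_2)
=A_\chi(\gamma_2,\ r_j\delta_2-s_j\gamma_1),
\]
where $r_j,s_j\geq0$ and $\sum r_j=\sum s_j=1$. So $F_j$ is spanned by $\gamma_2$ and $v_j=r_j\delta_2-s_j\gamma_1$.

If $r_j=0$, then $Y_j$ has closed geodesics with class in $\Q\gamma_1$ that avoid the glued edges. They lie on $X$ outside $\Cc_1$, which is impossible. Hence $r_j>0$.

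Now take $\chi\in\Dc$ with $\chi(\delta_2)=-\chi(\gamma_1)$. Each $Y_j(\chi)$ is periodic in the direction of $\chi(\gamma_1)$, and it supplies a cylinder on $X(\chi)$ in that direction with core in $\Q v_j\neq\Q\gamma_1$. By (C3), all the $v_j$ are proportional. Thus $r_j=s_j$ and $F_j=E_1$.
\end{proof}

The same statement holds for $\Cc_2$ and $E_2$.

\subsection{Changing one of the two classes}

For $g\in\SL_2(\Z)$, let $g^{(i)}\in\Sp(H)$ fix $\gamma_i$ and $\delta_i$ and act on $E_i$ with matrix $g$ in the given basis. Let $x_i(\chi)$ be the row vector of values of $A_\chi(\gamma_i,\cdot)$ on that basis. Then
\[
x_i(\chi\circ g^{(i)})=x_i(\chi)\,g.
\]
For $\chi\in\Dc$, the vector $x_i(\chi)$ lies in the half-plane $\Pi$ of vectors with positive first entry. Let $\Dc_\varepsilon\subset\Dc$ be the connected open set on which $\operatorname{area}(\Delta)<\varepsilon\operatorname{area}(\Cc_i)$ for $i=1,2$.

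\begin{prop}\label{prop:moves}
There are $\varepsilon\in(0,1)$, an integer $m\geq1$, and a set of \emph{permitted} pairs $(x,g)\in\Pi\times\SL_2(\Z)$ with $xg\in\Pi$, invariant under positive scaling of $x$, with the following properties.
\begin{enumerate}
\item[(a)] If $\chi$ and $\chi\circ g^{(i)}$ lie in $\Dc_\varepsilon$ and $(x_i(\chi),g)$ is permitted, then $X(\chi)$ and $X(\chi\circ g^{(i)})$ are isomorphic translation surfaces, and $g^{(i)}\in\Gamma$.
\item[(b)] If $g$ is the $m$-th power of a unipotent element of $\SL_2(\Z)$ and $x,xg\in\Pi$, then $(x,g)$ is permitted.
\item[(c)] For each $N$ there is an integer $\kappa(N)$ such that every primitive $x\in\Pi\cap\Z^2$ belongs to a permitted pair $(x,g)$ with $g\equiv I\pmod N$ and $|xg|\leq\kappa(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\widetilde\SL_2(\Z)$ be the group of all lifts of the maps $x\mapsto xg$ to the universal cover of $\R^2\setminus\{0\}$. Fix a lift of $\Pi$ to this cover. If $x,xg\in\Pi$, then exactly one lift $\tilde g$ of $g$ takes the lift of $x$ to the lift of $xg$. We will construct a normal subgroup $G\subset\widetilde\SL_2(\Z)$ of finite index, and call $(x,g)$ permitted if $\tilde g\in G$.

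Take $i=1$, and normalize $\chi(\gamma_1)=(1,0)$ and $\chi(\delta_1)=(0,1)$. The cylinders of $\Cc_1$ then do not depend on $\chi$. By Lemma \ref{lem:torus}, there is a function $\tau$ from the vertices of $Y(\chi)$ to $\Q$ such that the class of an edge from $v$ to $w$ lies in $E_1+(\tau(w)-\tau(v))\gamma_1$. For a positive integer $r$, let $E\subset E_1$ be $1/r$ times the lattice generated by the given basis. Choose $r$ so that $E$ contains the $E_1$-components of all edges, $\tau$ takes values in $\frac1r\Z\cap[-r,r]$, and all boundary edges of $\Cc_1$ have lengths in $\frac1r\Z$.

Integration gives a branched covering $Y(\chi)\to\R^2/\chi(E)$ that sends each vertex $v$ to $(\tau(v),0)$. Comparing areas shows that its degree is $r^2$. All vertices and all glued edges are sent into the image of the segment $J=[-r,r]\times\{0\}$. If $\varepsilon\leq1/(2r^2)$ and $\chi\in\Dc_\varepsilon$, then $J$ embeds in the torus. Indeed, $\det(\cdot,\chi(\gamma_2))$ is injective on $J$, and it varies there by less than its least positive value on $\chi(E)$.

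Cutting along the preimage of $J$, we see that $X(\chi)$ is determined by a \emph{pattern} over the slit torus. A pattern consists of two pieces of data:
\begin{itemize}
\item an unbranched covering of degree $r^2$ of the torus cut open along $J$;
\item a matching, by translations, of the horizontal segments of length $1/r$ that make up the boundary of this covering and the boundaries of the cylinders of $\Cc_1$.
\end{itemize}
Over a given slit torus there are finitely many patterns up to isomorphism.

Let $\mathcal S\subset\GL_2^+(\R)$ be the set of all matrices $\chi|_{E_1}$ for which $J$ embeds in the torus, whether or not $\chi\in\Dc$. Patterns form a finite covering space of $\mathcal S$. The right action of $\SL_2(\Z)$ on $\mathcal S$ does not change the slit torus, so it lifts to this covering space and preserves the surface that a pattern defines.

The set $\mathcal S$ is open and stable under multiplication by scalars greater than $1$, and large scalars carry any compact subset of $\GL_2^+(\R)$ into it. Hence its inclusion in $\GL_2^+(\R)$ is a weak homotopy equivalence. A point of its universal cover is therefore a matrix in $\mathcal S$ together with a lift of its second row, which is $x_1(\chi)$. Over the universal cover the patterns form finitely many sheets, and $\widetilde\SL_2(\Z)$ permutes them. Let $G_1$ be the kernel of this permutation action. Define $G_2$ in the same way, decreasing $\varepsilon$ if necessary, and put $G=G_1\cap G_2$.

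The lift of $\Pi$ determines a lift of the normalized set $\Dc_\varepsilon$ to the universal cover of $\mathcal S$. By connectedness, the patterns of all the $X(\chi)$ lie on one sheet. The group $G$ preserves this sheet, which gives the isomorphism in (a). The pair remains permitted for all nearby $\chi$, so $g^{(i)}$ is a transition map between period charts of $\M$. Thus it lies in $\Gamma$.

For (b), let $m$ be the index of $G$. The path $s\mapsto xg^s$, $0\leq s\leq1$, is a straight segment, so it stays in $\Pi$. Hence $\tilde g$ is the lift along the one-parameter group $g^s$. It is an $m$-th power in $\widetilde\SL_2(\Z)$, and so it lies in $G$.

For (c), note that $\widetilde\SL_2(\Z)$ is transitive on the lifts of primitive vectors. The subgroup of elements of $G$ that are trivial modulo $N$ therefore has finitely many orbits on them. In each orbit that meets the lift of $\Pi$, choose a representative in that lift. Let $\kappa(N)$ bound their lengths.
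\end{proof}

\subsection{Monodromy and realization}

The next proof produces a unipotent radical from transvections, as in \cite{SV}.

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Let $g$ be as in Proposition \ref{prop:moves}(b). The half-planes $\Pi$ and $\Pi g^{-1}$ overlap. Choose $\chi$ so that $x_i(\chi)$ is a very short vector in the overlap, while $E_i$ and its symplectic complement both have area $1$. Then $\chi$ and $\chi\circ g^{(i)}$ lie in $\Dc_\varepsilon$, and so $g^{(i)}\in\Gamma$. Thus $\Gamma$ contains a nontrivial transvection along each nonzero vector of $E_1$ and of $E_2$.

Repeat the whole construction with a perturbation of the same marked surface $X_0$ for which $A_\chi(\gamma_1,\gamma_2)<0$. This gives planes $E_i'\subset\gamma_i^\perp$, complementary to $\Q\gamma_i$, with the same property. If $E_i'=E_i$ for both $i$, then the areas of $\Cc_1$ and $\Cc_2$ are given by the same formulas for both perturbations. The remaining area for the new perturbation is then $A_\chi(\gamma_1,\gamma_2)<0$, which is absurd. So we may assume that $E_1'\neq E_1$.

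Choose $v\in E_1$ and $s\neq0$ with $v+s\gamma_1\in E_1'$. Suitable powers of the transvections along these two vectors agree on $\gamma_1^\perp/\Q\gamma_1$. Their quotient lies in the unipotent radical of the stabilizer of $\R\gamma_1$, which is a Heisenberg group. Its image in the abelianization $E_1\otimes\R$ of that group is a nonzero multiple of $v$. Conjugating by a transvection along another vector of $E_1$ gives a second element with independent image. The two elements generate a lattice in the Heisenberg group.

The group $\Gamma$ is Zariski dense in $\Sp_4(\R)$ \cite[Corollary 1.7]{Filip}. In a simple Lie group of real rank at least two, a discrete Zariski dense subgroup that contains a lattice in the unipotent radical of a proper parabolic subgroup is itself a lattice \cite{BM}. Hence $\Gamma$ has finite index in $\Sp(H_\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:unique}]
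Characters of positive area, taken modulo $\GL_2^+(\R)$, correspond to symplectic planes in the dual of $H\otimes\R$. These form the space $\Sp_4(\R)/S$, where $S=\SL_2(\R)\times\SL_2(\R)$. The characters that are not realized therefore correspond to a proper closed $S$-invariant subset of $\Gamma\backslash\Sp_4(\R)$.

The group $S$ is a maximal connected subgroup generated by unipotents. By Theorem \ref{thm:arith} and Ratner's theorem \cite{Ratner}, the subset is a union of closed $S$-orbits of finite volume. Since $S$ has finite centralizer and lies in no proper parabolic subgroup, the union of infinitely many such orbits is dense \cite{DM,MS}. So the subset consists of finitely many orbits.

For each of them, $\Gamma$ meets the corresponding conjugate of $S$ in a Zariski dense subgroup. The unique line in $\Lambda\otimes\R$ fixed by that conjugate is therefore rational, and the characters in question are eigencharacters. This proves (1).

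Part (2) follows from (1), Lemma \ref{lem:closed}, and Proposition \ref{prop:unique} with $T=T'$. Part (3) follows from the proposition and the fact that the vectors of a curve form one $\Gamma$-orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
We may replace $N$ by an even multiple such that the form $D$ is unimodular at all primes not dividing $N$. For large $d$, the number of curves of discriminant $d$ is the number of $\Gamma$-orbits of classes in $\Lambda/N\Lambda$ that contain a primitive vector of discriminant $d$.

The form is indefinite of rank $5$. By strong approximation \cite[Chapter 9]{Cassels}, a class contains such a vector if and only if it does so over every $\Z_p$. For $p\nmid N$ this is automatic, since the lattice splits off a hyperbolic plane. For $p\mid N$, the values of the form on the primitive vectors of the class make up a compact open subset of $\Z_p$. This proves periodicity.

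If a curve in $\M$ is non-arithmetic, then $D(T)$ is not a square and $\chi$ is injective on $H$. The order of the curve is then $\Q[T]\cap\operatorname{End}(H_\Z)$, whose elements of trace zero are the integer multiples of $T$. So the order determines $D(T)$. The second assertion now follows from the first, Lemma \ref{lem:closed}, and \cite[Theorem 1.5]{EFW}.
\end{proof}

\section{Butterfly moves}\label{sec:moves}

In this section we prove Proposition \ref{prop:unique}. In \S\ref{sub:coord} we turn Proposition \ref{prop:moves} into moves on integer vectors. In \S\ref{sub:descent} we use these moves to make one coordinate bounded. In \S\ref{sub:period} we show that the Teichm\"uller curve then depends periodically on the one parameter that remains large. In \S\ref{sub:end} we show that it depends only on a congruence class.

\subsection{Coordinates and moves}\label{sub:coord}

For $T\in\Lambda\otimes\R$, put $\theta(x,y)=\langle Tx,y\rangle$ and
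\[
e_i=\theta(\gamma_i,\delta_i),\quad h=\theta(\gamma_1,\gamma_2),\quad
a=\theta(\gamma_1,\delta_2),\quad b=\theta(\gamma_2,\delta_1),\quad t=\theta(\delta_1,\delta_2).
\]
The conditions $\operatorname{tr}T=0$ and $T^2=D\cdot I$ give
\begin{equation}\label{eq:D}
e_1+e_2+h=0,\qquad D=ab+ht-e_1e_2.
\end{equation}
We identify $T$ with $(e_1,e_2,a,b,t)$. We call $h$ its \emph{height} and write $|e|=\max(|e_1|,|e_2|)$.

After multiplying all vectors by a fixed positive integer, we may assume that $\Lambda\subset\Z^5$. Replace $m$ by an even multiple so that the greatest common divisor of the coordinates of any primitive vector of $\Lambda$ divides $m$. From now on a \emph{vector} is an element of $\Z^5$ with this divisibility property and with discriminant $D$. We assume that $D$ is large. All constants are independent of $D$.

An eigencharacter $\chi$ of $T$ with area $1$ satisfies
\[
2\sqrt D\,A_\chi(x,y)=\sqrt D\,\langle x,y\rangle+\theta(x,y).
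\]
The three areas in Lemma \ref{lem:chart} are therefore proportional to $\sqrt D+e_1$, $\sqrt D+e_2$ and $h$. Call $T$ \emph{admissible} if $|e|\leq\sqrt D/2$ and $0<h\leq\varepsilon\sqrt D/4$. In this case $\chi\in\Dc_\varepsilon$, and $X(\chi)$ generates a Teichm\"uller curve. We write $T\sim T'$ if two admissible vectors give the same curve.

Set
\[
B_1=\begin{pmatrix}h&a\\-b&t+e_1\end{pmatrix},\qquad
B_2=\begin{pmatrix}h&b\\-a&t+e_2\end{pmatrix},\qquad
\text{so that}\quad \det B_i=D-e_i^2.
\]
The pair $(e_i,B_i)$ determines $T$, and the first row $x$ of $B_i$ is a positive multiple of $x_i(\chi)$. Precomposing $\chi$ with $g^{(i)}$ replaces $(e_i,B_i)$ by $(e_i,B_ig)$. If $(x,g)$ is permitted and both vectors are admissible, we call this a \emph{move of type $i$}. By Proposition \ref{prop:moves}(a), moves preserve the Teichm\"uller curve.

Whether the pair is permitted depends only on $g$ and the first row of $B_i$. A move has \emph{level $N$} if $g\equiv I\pmod N$, in which case it preserves $T$ modulo $N$. The rules are symmetric under the exchange of $(e_1,a)$ with $(e_2,b)$.

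By Proposition \ref{prop:moves}(b), for each $k\in m\Z$ we have the following moves of type $1$:
\begin{align*}
&\text{the \emph{twist}:}&& a\mapsto a+kh,\quad\text{with $e_1,e_2,b$ fixed};\\
&\text{the \emph{slide}:}&& h\mapsto h+ka,\quad b\mapsto b-k(t+e_1),\quad\text{with $e_1,a$ fixed}.
\end{align*}
Twists of both types show that, for fixed $D$, the curve depends only on $e_1$, $h$, and the residues of $a$ and $b$ modulo $mh$.

Let $c(B)$ denote the greatest common divisor of the entries of $B$. A common divisor of $c(B_1)$ and $c(B_2)$ divides $a$, $b$, $e_1\pm e_2$ and $2t$. Hence
\begin{equation}\label{eq:content}
\gcd\bigl(c(B_1),c(B_2)\bigr)\mid 2m.
\end{equation}

We will also use the following consequence of Linnik's theorem \cite[Chapter 18]{IK}.
\begin{itemize}
\item[(L)] If $q\leq(\log D)^{O(1)}$ and $0<n\leq D^2$, then each invertible class modulo $q$ contains a prime $p\nmid n$ with $\log D<p\leq(\log D)^{O(1)}$.
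\end{itemize}
To see this, take a prime $r\nmid q$ comparable to $(\log D)^2$. The class has $r-1$ invertible lifts modulo $qr$. Their least primes are distinct and have size $(qr)^{O(1)}$, and only $O(\log D)$ primes are excluded.

\subsection{Lowering the height}\label{sub:descent}

\begin{lem}\label{lem:descent}
For each multiple $N$ of $m$ there is an integer $K=K(N)$ with the following property. Suppose that $|e|\leq\sqrt D/3$ and $0<h\leq\sqrt D/K^2$, and let $d=\gcd(h,b)$. Then a chain of moves of level $N$ joins $T$ to a vector of height at most $K$. Along the chain, all heights after the first are at most $Kd$, the coordinate $e_2$ varies by at most $Kd$, and $|e|$ varies by at most $\sqrt D/30$.
\end{lem}

\begin{proof}
Put $\kappa=\kappa(N)$ and $M=N(\kappa!)^2$. We define an operation $O_1$, made of two moves of type $1$ and level $N$.

By Proposition \ref{prop:moves}(c), the first move can bring the first row of $B_1$ to the form $cx$. Here $c$ is the original value of $\gcd(h,a)$, and $x=(x_1,x_2)$ is primitive with $0<x_1\leq\kappa$. Let $y=(y_1,y_2)$ be the second row after this move.

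The second move applies the unipotent map $z\mapsto z+kN\det(x,z)\,x$ to both rows. It fixes the first row and adds $ks$ to $y_1=-b$, where $s=Nx_1(x_1y_2-x_2y_1)$. By the Chinese remainder theorem we can choose $k$ so that
\[
\gcd(cx_1,\,y_1+ks)=\gcd(cx_1,\,y_1,\,s)=\gcd(cx_1,\,y_1,\,Nx_1^2y_2).
\]
So after $O_1$ the height is at most $\kappa c$, and $\gcd(h,b)$ divides $Mc(B_1)$. Since $c(B_2)$ divides $\gcd(h,b)$, it follows from \eqref{eq:content} that $c(B_2)$ divides $2mM$. Note that $O_1$ changes neither $e_1$ nor $c(B_1)$. Define $O_2$ symmetrically.

Now apply $O_2$, $O_1$ and $O_2$ in turn. After the first operation, $c(B_1)$ divides $2mM$. After the second, $\gcd(h,b)$ divides $2mM^2$. After the third, $h\leq2m\kappa M^2$. The successive heights are also at most $\kappa d$, $\kappa^2d$ and $\kappa^3d$. Only $O_1$ changes $e_2$, and it does so by at most $\kappa^2d$.

Take $K\geq\max(2m\kappa M^2,\,\kappa^3,\,100/\varepsilon)$. Then $Kd\leq\varepsilon\sqrt D/100$. So all vectors in the chain are admissible, and the bound on the variation of $|e|$ holds.
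\end{proof}

Fix $K_0=K(m)$ and $H_0=\kappa(m)K_0$. We may assume that $K(N)\geq K_0$ for all $N$.

\subsection{Periodicity}\label{sub:period}

If $h^2\mid n$, let $T[n]$ be the vector with the same $D,h,a,b$ as $T$, and with $(e_1+n,e_2-n)$ in place of $(e_1,e_2)$. Its last coordinate is determined by \eqref{eq:D}. It differs from $t$ by a multiple of $n/h$.

\begin{lem}\label{lem:translate}
Suppose that a chain of moves joins $T$ to $T'$ through vectors of height at most $H_1$, and that $m(H_1!)^2$ divides $n$. If the translates by $n$ of all vectors in the chain are admissible, then $T[n]\sim T'[n]$.
\end{lem}

\begin{proof}
It is enough to treat a single move, say of type $1$ with matrix $g$. The matrices $B_1$ of $T$ and $T[n]$ have the same first row, and their second rows are congruent modulo $n/h$. So $g$ also defines a move from $T[n]$. The result has the same $e_1$, height $h'$ and coordinate $a$ as $T'[n]$. Its coordinate $b$ agrees with that of $T'[n]$ modulo $n/h$, which is a multiple of $mh'$. A twist completes the proof.
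\end{proof}

Vectors of bounded height thus form a periodic graph. We now show that one can travel steadily in one direction in this graph.

\begin{lem}\label{lem:period}
There are a finite set $\Pc$ of primes and a positive integer $P$ such that the following hold for large $D$.
\begin{enumerate}
\item[(a)] Suppose that $0<h\leq H_0$ and that no prime of $\Pc$ divides $D-e_1^2$. If $P\mid n$ and $|e_1|,|e_1+n|\leq\sqrt D/4$, then $T\sim T[n]$. The symmetric statement with $e_2$ also holds.
\item[(b)] Every vector with $|e|\leq\sqrt D/10$ and $0<h\leq\sqrt D/K_0^2$ is equivalent to a \emph{base vector}. By this we mean a vector with
\[
0<h\leq K_0,\qquad 0<a\leq mK_0,\qquad |e|\leq\sqrt D/5,
\]
such that no prime of $\Pc$ divides $(D-e_1^2)(D-e_2^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first describe a \emph{step} from a vector of height at most $H_0$. Twist so that $0<a\leq mh$, and let $c=\gcd(h,ma)$. Take a prime $p\leq(\log D)^{O(1)}$ with
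\begin{equation}\label{eq:step}
p\equiv h/c\pmod{ma/c},\qquad p\nmid D-e_1^2.
\end{equation}
A slide changes the height to $cp$ and changes $e_2$ to $-e_1-cp$. Since $p\nmid\det B_1$, the new value of $b$ is prime to $p$. The new value of $\gcd(h,b)$ is therefore at most $c\leq H_0$. Now apply Lemma \ref{lem:descent} with $N=m$. We arrive at a vector of height at most $K_0$, whose first coordinate is
\begin{equation}\label{eq:shift}
e_1'=e_1+cp+j,\qquad |j|\leq J_0:=K_0(H_0+1).
\end{equation}

Put $R=(m^2H_0)!$ and $S=4(2J_0+1)R$. Using the prime number theorem for progressions, choose $Z>R+10(J_0+K_0)$ and a set $\Pc$ of primes in $(Z,2Z)$ that has exactly $2S$ members in each invertible class modulo $R$. Call a vector \emph{good} if its height is at most $H_0$ and at most $S$ primes of $\Pc$ divide $D-e_1^2$.

We claim that from each good vector there is a step, with $p\in\Pc$, to another good vector. Since $ma/c$ divides $R$, at least $S$ primes $p\in\Pc$ satisfy \eqref{eq:step}. Choose $S$ of them, and a step for each. For fixed $q\in\Pc$, the numbers $cp$ are distinct modulo $q$, and $D$ has at most two square roots modulo $q$. By \eqref{eq:shift}, $q$ divides $D-(e_1')^2$ for at most $2(2J_0+1)$ of the steps. Summing over $q$, we find a step for which at most $2(2J_0+1)|\Pc|/S\leq S$ primes of $\Pc$ divide $D-(e_1')^2$. This proves the claim.

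To prove (a), start at $T=T_0$ and take such steps $T_0,T_1,T_2,\dots$. Each step increases $e_1$ by a positive bounded amount. All intermediate heights are bounded by a constant $H_1$. After a bounded number of steps we find $i<j$ such that $T_i$ and $T_j$ have the same height $h$, the same $a$ and $b$ modulo $mh$, and the same $e_1$ modulo $m(H_1!)^2$. Up to twists we then have $T_j=T_i[\nu]$, where $m(H_1!)^2\mid\nu$ and $0<\nu\leq\nu_0$ for a constant $\nu_0$. Lemma \ref{lem:translate} gives
\[
T[k\nu]\sim T_j[k\nu]\sim T_i[(k+1)\nu]\sim T[(k+1)\nu]
\]
whenever $|e_1+k\nu|\leq\sqrt D/4$. The translated chains are admissible because $e_1$ varies by a bounded amount along them. So (a) holds with $P=\nu_0!$.

For (b), first apply Lemma \ref{lem:descent} to make $h\leq K_0$, and then take one step as follows. For each $q\in\Pc$, choose a nonzero residue of $p$ modulo $q$ so that
\[
q\nmid D-(e_1+cp+j)^2\qquad\text{for all }|j|\leq J_0+K_0.
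\]
This is possible because $q>Z$. By (L), some prime $p\leq(\log D)^{O(1)}$ has these residues and satisfies \eqref{eq:step}. After the step, both $e_1'$ and $-e_2'$ have the form $e_1+cp+j$ with $|j|\leq J_0+K_0$. A final twist gives a base vector.
\end{proof}

\subsection{From periodicity to congruence classes}\label{sub:end}

Let $N_1$ be a common multiple of $P$, of $(mH_0)!$ and of the primes in $\Pc$. Put $N=N_1^2$. Fix a base vector $T^0$, and mark its coordinates with the superscript $0$. Both $h^0$ and $a^0$ divide $N_1$.

\begin{lem}\label{lem:row}
Let $T$ and $T'$ be admissible vectors with $|e|\leq\sqrt D/4$ that are congruent to $T^0$ modulo $N_1$. Suppose that they have the same pair $(h,a)$ and that $\gcd(h,a)\leq K_0$. Then $T\sim T'$. The same holds with $b$ in place of $a$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:moves}(c), a single matrix defines moves of type $1$ from both vectors that bring their common height down to at most $\kappa(m)K_0=H_0$. The resulting vectors have the same $(h,a)$ and are congruent to each other modulo $N_1$. Up to a twist, one is therefore a translate of the other by a multiple of $P$. Their coordinates $e_1$ are still congruent to $e_1^0$ modulo each prime of $\Pc$. So Lemma \ref{lem:period}(a) applies.
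\end{proof}

\begin{lem}\label{lem:final}
If $T\equiv T^0\pmod N$, and $T$ satisfies $|e|\leq\sqrt D/10$ and $0<h\leq\sqrt D/K(N)^2$, then $T\sim T^0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:descent} we may assume that $h\leq K(N)$ and $|e|\leq\sqrt D/7$. All later heights will be $(\log D)^{O(1)}$, so the vectors below are admissible and satisfy $|e|\leq\sqrt D/4$. As long as we use moves of level $N$, we can write $h=h^0s$ with $s\equiv1\pmod{N_1}$. In particular, $s$ is prime to $N$.

\emph{Step 1: making $s$ prime.} Consider the following operation of type $1$. Apply a twist of level $N$ so that $0<a\leq Nh$, and put $d=\gcd(s,a)$. The slide with parameter $kN$ replaces $s$ and $b$ by
\[
s'=dp,\qquad b'=b-kN(t+e_1),\qquad\text{where}\quad p=\frac sd+k\,\frac N{h^0}\,\frac ad.
\]
The numbers $s/d$ and $(N/h^0)(a/d)$ are coprime.

Let $r$ be a prime dividing $d$. It does not divide $N$, so it is odd. At most one residue of $k$ modulo $r$ gives $r\mid p$. Unless $r\mid c(B_1)$, at most one residue gives $r\mid b'$. For each $r$, fix a residue of $k$ that avoids the first possibility, and also the second when $r\nmid c(B_1)$. This confines $p$ to an invertible residue class. By (L) we may take $p$ to be a prime that does not divide $D(D-e_1^2)$, with $\log D<p\leq(\log D)^{O(1)}$.

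Since $p$ divides the new height but not $\det B_1$, it divides neither $a$ nor $b'$. Thus, after the operation, every prime factor of $\gcd(s,b)$ divides $c(B_1)$. By \eqref{eq:content}, none of these primes divides $c(B_2)$. The symmetric operation of type $2$ therefore produces a vector with $\gcd(s,a)=1$. One more operation of type $1$, now with $d=1$, gives
\[
T\equiv T^0\pmod N,\qquad h=h^0p,\qquad p\nmid aDN,
\]
where $p$ is a large prime.

\emph{Step 2: replacing $a$ by $a^0$.} There is a residue $\beta\neq0$ modulo $p$ such that $D-a\beta$ and $D-a^0\beta$ are both squares modulo $p$, possibly zero. Indeed, $p\nmid aa^0D$, and so the standard evaluation of quadratic character sums gives
\[
\sum_{\beta\bmod p}\left(1+\Bigl(\frac{D-a\beta}p\Bigr)\right)\left(1+\Bigl(\frac{D-a^0\beta}p\Bigr)\right)\geq p-1,
\]
while the term $\beta=0$ is at most $4$. Choose an integer $b^*$ with $b^*\equiv b^0\pmod N$ and $b^*\equiv\beta\pmod p$.

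For each $a^*\in\{a,a^0\}$, choose $0\leq e_1^*<Np$ with
\[
e_1^*\equiv e_1^0\pmod N,\qquad (e_1^*)^2\equiv D-a^*b^*\pmod p,
\]
and put $e_2^*=-e_1^*-h$. The number $D-a^*b^*+e_1^*e_2^*$ is divisible by $p$ and is congruent to $h^0t^0$ modulo $N$. It therefore equals $ht^*$ for an integer $t^*$. Since $p\equiv1\pmod{N_1}$, we have $t^*\equiv t^0\pmod{N_1}$.

In this way we obtain two vectors $T_1$ and $T_2$ of discriminant $D$, both congruent to $T^0$ modulo $N_1$. Their coordinates $(h,a,b)$ are $(h,a,b^*)$ and $(h,a^0,b^*)$ respectively. Both $\gcd(h,a)$ and $\gcd(h,b^*)$ divide $h^0$. So the two forms of Lemma \ref{lem:row} give $T\sim T_1\sim T_2$.

\emph{Step 3: replacing $h$ by $h^0$.} The number $(h^0-h)/a^0$ is a multiple of $N/a^0$, and hence of $N_1$. The slide with this parameter takes $T_2$ to a vector that is congruent to $T^0$ modulo $N_1$ and has $(h,a)=(h^0,a^0)$. By Lemma \ref{lem:row}, this vector is equivalent to $T^0$.
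\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Take $N$ as above. Every character of positive area determines a ray of real vectors $T$ of positive discriminant. The inequalities
\[
|e|<\sqrt D/10,\qquad 0<h<\sqrt D/K(N)^2
\]
depend only on this ray. They define a nonempty open subset of $\Dc_\varepsilon$, and hence an open set $U\subset\widehat\M$. By Lemma \ref{lem:closed}, we can choose $D_0$ so that Lemma \ref{lem:dense} applies, with this $U$ and $N$, to every curve of discriminant greater than $D_0$. Increase $D_0$ so that the lemmas of this section apply as well.

Now let $V$ and $V'$ be as in the proposition. Some point of $U$ lies over $V$. By Lemma \ref{lem:period}(b), $V$ is the curve of a base vector $T^0$. This vector was reached by moves, so it is a vector of $V$ by Proposition \ref{prop:moves}(a).

The vectors of $V$ form one $\Gamma$-orbit, as do those of $V'$. By hypothesis these two orbits have the same image in $\Lambda/N\Lambda$. So $V'$ has a vector congruent to $T^0$ modulo $N\Lambda$. By Lemma \ref{lem:dense}, we may take it to be the vector of a point of $U$ over $V'$. Lemma \ref{lem:final} shows that it is equivalent to $T^0$. Hence $V'=V$.
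\end{proof}

\begin{thebibliography}{EMMW}

\bibitem[AEM]{AEM} A. Avila, A. Eskin, M. M\"oller, \emph{Symplectic and isometric $\SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

\bibitem[BJJP]{BJJP} M. Bainbridge, C. Johnson, C. Judge, I. Park, \emph{Haupt's theorem for strata of abelian differentials}, arXiv:2002.12901.

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem[BM]{BM} Y. Benoist, S. Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem[CDF]{CDF} G. Calsamiglia, B. Deroin, S. Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. 33 (2023).

\bibitem[Cal]{Calta} K. Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. 17 (2004).

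\bibitem[Cas]{Cassels} J. W. S. Cassels, \emph{Rational quadratic forms}, Academic Press, 1978.

\bibitem[CW]{CW} D. Chen, A. Wright, \emph{The WYSIWYG compactification}, J. Lond. Math. Soc. 103 (2021).

\bibitem[DM]{DM} S. G. Dani, G. A. Margulis, \emph{Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 101 (1991).

\bibitem[EFW]{EFW} A. Eskin, S. Filip, A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel, A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fi]{Filip} S. Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).

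\bibitem[Ha]{Haupt} O. Haupt, \emph{Ein Satz \"uber die Abelschen Integrale 1. Gattung}, Math. Z. 6 (1920).

\bibitem[HL]{HL} P. Hubert, S. Leli\`evre, \emph{Prime arithmetic Teichm\"uller discs in $\mathcal H(2)$}, Israel J. Math. 151 (2006).

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Ka]{Kap} M. Kapovich, \emph{Periods of abelian differentials and dynamics}, Contemp. Math. 744 (2020).

\bibitem[LN1]{LN1} E. Lanneau, D.-M. Nguyen, \emph{Teichm\"uller curves generated by Weierstrass Prym eigenforms in genus 3 and genus 4}, J. Topol. 7 (2014).

\bibitem[LN2]{LN2} E. Lanneau, D.-M. Nguyen, \emph{Weierstrass Prym eigenforms in genus four}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[LF]{LF} T. Le Fils, \emph{Periods of abelian differentials with prescribed singularities}, Int. Math. Res. Not. (2022).

\bibitem[Mc1]{Mc03} C. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

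\bibitem[Mc2]{Mc05} C. McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).

\bibitem[Mc3]{Mc06} C. McMullen, \emph{Prym varieties and Teichm\"uller curves}, Duke Math. J. 133 (2006).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel, A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[MW]{MW} M. Mirzakhani, A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017).

\bibitem[MT]{MT} M. M\"oller, D. Torres-Teigell, \emph{Euler characteristics of Gothic Teichm\"uller curves}, Geom. Topol. 24 (2020).

\bibitem[MS]{MS} S. Mozes, N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Ra]{Ratner} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

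\bibitem[SV]{SV} S. Singh, T. N. Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014).

\bibitem[SW]{SW} J. Smillie, B. Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004).

\bibitem[Wi1]{Win1} K. Winsor, \emph{Dynamics of the absolute period foliation of a stratum of holomorphic 1-forms}, arXiv:2109.12669.

\bibitem[Wi2]{Win2} K. Winsor, \emph{Isoperiodic forms and invariant subvarieties of connected strata}, arXiv:2606.01587.

\bibitem[Wr]{Wright} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015).

\end{thebibliography}

\end{document}
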